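\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf{Pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\newcommand{\fr}[1]{\|#1\|_{\mathrm F}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\conv}{conv}
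\DeclareMathOperator{\artanh}{artanh}

\title{The Sharp Threshold for Optimal Mixing of Glauber Dynamics for the Sherrington--Kirkpatrick Model under Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the temperatures at which Glauber dynamics for the Sherrington--Kirkpatrick model mixes rapidly in all external fields at once. There is a constant $\beta_*\in(0.61,0.65)$ such that the following holds with high probability over the disorder. If $\beta<\beta_*$, the chain mixes in $O_\beta(n\log(n/\eps))$ steps from every initial state and in every field. If $\beta>\beta_*$, some field makes the mixing time exponential in $n$. The first statement extends Wang's theorem for $\beta<1/2$. The second shows that no further open range of temperatures is possible, although the zero-field chain mixes rapidly for all $\beta<1$. The threshold is the point at which the TAP free energy stops being globally convex. The main ingredient is a deterministic covariance criterion, proved by comparing the true and the TAP free energies along a Hamilton--Jacobi equation.
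\end{abstract}

\tableofcontents

\section{Introduction}

The Sherrington--Kirkpatrick (SK) model \cite{SK75} is the basic mean-field spin glass. Let $W\sim\mathrm{GOE}(n)$, so that $W$ is symmetric with independent entries $W_{ij}\sim\mathcal N(0,1/n)$ for $i<j$ and $W_{ii}\sim\mathcal N(0,2/n)$. The Gibbs measure at inverse temperature $\beta\ge0$ and external field $h\in\R^n$ is
\[
\mu_{\beta,h}(x)\propto\exp\Big(\frac\beta2x^\top Wx+h^\top x\Big),\qquad x\in\{\pm1\}^n .
\]
It does not depend on the diagonal of $W$, which we keep for convenience. One step of Glauber dynamics $P_{\beta,h}$ picks a uniformly random site and resamples its spin given all the others. We write
\[
\Tmix(\eps;P_{\beta,h}):=\max_x\min\{t:d_{\mathrm{TV}}(P_{\beta,h}^t(x,\cdot),\mu_{\beta,h})\le\eps\}.
\]

Wang \cite{Wan26} proved that for $\beta<1/2$ the mixing time is $O_\beta(n\log(n/\eps))$ \emph{simultaneously for all fields}. The field may thus depend on $W$, and the bound covers every pinning and every exponential tilt of the model. Boban, Li and Oveis Gharan \cite{BLO26} obtained a spectral gap up to $\beta=1/2+5\cdot10^{-5}$. At zero field, a spectral gap and cutoff have since been established throughout the high-temperature phase $\beta<1$ \cite{Ope26a,Ope26b}.

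It is natural to ask whether Wang's theorem also holds for all $\beta<1$. We show that it does not, and we find the threshold at which it fails.

\begin{theorem}\label{thm:main}
There is a constant $\beta_*\in(0.61,0.65)$, defined in Theorem~\ref{thm:threshold}, with the following property. For every $\beta\ne\beta_*$ there are $c_\beta,C_\beta>0$ such that, for large $n$, with probability at least $1-e^{-c_\beta n}$:
\begin{enumerate}
\item[(a)] if $\beta<\beta_*$, then
\[
\Tmix(\eps;P_{\beta,h})\le C_\beta\,n\log(n/\eps)\qquad\text{for all }h\in\R^n\text{ and }\eps\in(0,1);
\]
\item[(b)] if $\beta>\beta_*$, then $\Tmix(1/4;P_{\beta,h})\ge e^{c_\beta n}$ for some $h\in\R^n$.
\end{enumerate}
\end{theorem}

The order $n\log n$ in (a) is optimal, since in a very strong field a chain started at the opposite corner must update every site. The field in (b) depends on $W$, so there is no conflict with the zero-field results. We have no closed form for $\beta_*$. We do not treat the point $\beta=\beta_*$, or fields independent of $W$ when $\beta_*<\beta<1$.

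\subsection{Technical Overview}

Write $\av a:=n^{-1}\sum_ia_i$ for $a\in\R^n$, and apply scalar operations to vectors coordinatewise. For $m\in[-1,1]^n$ we always put $v:=1-m^2$. Let $\mathsf s(m_i)$ be the entropy of a $\pm1$ spin with mean $m_i$. The Thouless--Anderson--Palmer (TAP) free energy \cite{TAP77} is
\[
F_\beta(m):=-\sum_i\mathsf s(m_i)-\frac\beta2m^\top Wm-\frac{\beta^2n}4\av v^2 .
\]
On $(-1,1)^n$ its gradient is $\artanh m-\beta Wm+\beta^2\av vm$, and its Hessian is
\begin{equation}\label{eq:hess}
H_\beta(m)=\diag(1/v)-\beta W+\beta^2\Big(\av vI-\frac2nmm^\top\Big).
\end{equation}

\paragraph{The threshold.} Global convexity of $F_\beta$ is measured by
\[
\kappa_n(\beta):=\inf_{m\in(-1,1)^n}\lambda_{\min}(H_\beta(m)).
\]

\begin{theorem}\label{thm:threshold}
For $\beta\in[0,1]$, $\kappa_n(\beta)$ converges in probability to a constant $\kappa(\beta)$. The function $\kappa$ is continuous and has a unique zero $\beta_*$. It is positive on $[0,\beta_*)$ and negative on $(\beta_*,1]$, and $0.61<\beta_*<0.65$.
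\end{theorem}

To see why $\beta_*<1$, freeze the sites at which the top eigenvector of $W$ is small. The top eigenvalue of the remaining matrix changes little, while the stabilizing term $\beta^2\av v$ in \eqref{eq:hess} drops in proportion to the number of frozen sites.

\paragraph{Optimal mixing below the threshold.} By the work of Chen and Eldan \cite{CE25}, it suffices to bound the covariance in all fields. Set $\Gamma:=W+3I$. As a function of the inverse temperature $t$ and the field $h$, the log-partition function solves a viscous Hamilton--Jacobi equation with diffusion matrix $\Gamma$. The Legendre transform of $F_t$ solves the same equation up to the residual
\[
\cR_t(m):=\tr\big(\Gamma H_t(m)^{-1}\big)-3n\av v-tn\av v^2 .
\]
The difference of the two gradients then satisfies a linear equation whose zeroth-order coefficient involves only the \emph{TAP} Hessian. No prior bound on the true covariance is needed, and Gr\"onwall's inequality gives the following criterion.

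\begin{theorem}[Deterministic Covariance Criterion]\label{thm:criterion}
Let $W$ be any symmetric matrix with $\op W\le3$, and let $\beta\le1$ and $c,L>0$. Suppose that
\[
H_t(m)\succeq cI\quad\text{and}\quad|\nabla\cR_t(m)|\le L\qquad\text{for all }t\in[0,\beta],\ m\in(-1,1)^n .
\]
Let $\hat m_t(h)$ be the unique solution of $\nabla F_t(m)=h$. There is $K=K(c,L)$ such that, for all $t\in[0,\beta]$ and $h\in\R^n$,
\[
|\mean(\mu_{t,h})-\hat m_t(h)|\le K,\qquad\op{\cov(\mu_{t,h})}\le K .
\]
\end{theorem}

Here $|\cdot|$ is the unnormalized Euclidean norm. The hypothesis on $\cR_t$ is a statement about resolvents of $W$ and does not involve the Gibbs measure. We verify it by Gaussian integration by parts and chaining.

\paragraph{Slow mixing above the threshold.} Loss of convexity alone does not create a barrier, because the minimizers of a tilted free energy could form a connected ring. We show that just above $\beta_*$ every TAP Hessian has at most one soft direction. It follows that, in a suitable field, a hyperplane separates two regions of much lower free energy. Uniform TAP estimates for restricted partition functions turn this into a bottleneck. Larger values of $\beta$ reduce to this case by freezing spins.

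\subsection{Related Work}

\paragraph{Sampling from the SK model.} Spectral conditions on the interaction matrix give functional inequalities in all fields for $\beta<1/4$ \cite{BB19,EKZ22,AJKPV22}, and trickle-down arguments reach $\beta\approx0.295$ \cite{AKV24}. The range $\beta<1/2$ is due to Wang \cite{Wan26}, and Guo, Spielman and Zhang \cite{GSZ26} gave a sharper deterministic spectral-gap criterion. The result of \cite{BLO26} is stated at zero field and gives $O(n^2)$ mixing. Strong homogeneous fields are treated in \cite{BEAR26}.

For the zero-field model with $\beta<1$, sampling was first achieved in Wasserstein distance \cite{EAMS22,Cel24}. It is now possible in total variation, by algorithmic stochastic localization \cite{DLSS26,LSS26}, by simulated annealing \cite{HLY26,DHMR26}, and by Glauber dynamics itself \cite{Ope26a,Ope26b}. These works control the random fields generated by stochastic localization, not all fields. Exponentially slow mixing was known for large $\beta$ at zero field \cite{Sel25}. We know of no earlier slow-mixing result for $\beta<1$.

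\paragraph{The TAP free energy.} Gufler, Schertzer and Schmidt \cite{GSS23} observed that the TAP Hessian can have outliers of the wrong sign at special magnetizations. Approximating the Gibbs mean by a TAP solution along a localization path is central to \cite{EAMS22,HMP24,DLSS26,LSS26}. Our Hamilton--Jacobi equation is the Polchinski equation \cite{BBD24}, whose characteristics are Eldan's stochastic localization \cite{Eld13}. The closest precedent for Proposition~\ref{prop:resolvent} is the simultaneous word estimate of \cite{Ope26a}, which is also uniform over diagonal matrices and allows one resolvent factor. We need two factors and give a separate proof. The existence of $\kappa$ uses the subadditivity idea of Guerra and Toninelli \cite{GT02}. The estimates in Section~\ref{sec:tapbounds} adapt the many-replica method of Subag \cite{Sub18} and Chen, Panchenko and Subag \cite{CPS23}, together with the pinning lemma of \cite{Mon08,RT12}.

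\subsection{Notation}

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-cn}$ for large $n$. Constants $c,C>0$ may depend on $\beta$ and on other fixed parameters, but never on $n$. For an $n\times n$ matrix we write $\av A:=n^{-1}\tr A$, and $\lambda_2(A)$ is the second smallest eigenvalue of a symmetric $A$. Functions of $W$ are called Lipschitz with respect to the Frobenius norm. The Shannon entropy of a law $\nu$ is $\mathsf S(\nu)$.

\section{Preliminaries}

\subsection{Gaussian Tools}

The GOE density is proportional to $\exp(-n\fr W^2/4)$. We use that $\lambda_{\max}(W)\to2$ in $L^1$ and that $\op W\le5/2$ w.o.p., along with three standard facts.

\begin{lemma}[Concentration; see \cite{Led01}]\label{lem:conc}
Let $\cK$ be a closed convex set of symmetric matrices of positive GOE measure, possibly the whole space. If $f$ is $L$-Lipschitz on $\cK$, then under the GOE law conditioned on $\cK$,
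\[
\PP_\cK[|f-\E_\cK f|\ge s]\le2\exp(-ns^2/(4L^2)).
\]
\end{lemma}

\begin{lemma}[Sudakov--Fernique; see \cite{Vit00}]\label{lem:SF}
Let $X,Y$ be separable centered Gaussian processes with $\E(X_a-X_b)^2\le\E(Y_a-Y_b)^2$ for all $a,b$. Then $\E\sup_a(X_a+f_a)\le\E\sup_a(Y_a+f_a)$ for every deterministic $f$.
\end{lemma}

\begin{lemma}[Dudley; see \cite{Ver18}]\label{lem:dudley}
Let $X$ be a separable centered process on a metric space with covering numbers $N(\eps)$. If $\PP[|X_a-X_b|\ge s]\le2\exp(-s^2/(\sigma d(a,b))^2)$ for all $a,b,s$, then $\E\sup_{a,b}|X_a-X_b|\le C\sigma\int_0^\infty\sqrt{\log N(\eps)}\,d\eps$.
\end{lemma}

\subsection{Entropy Contraction and Mixing Time}

The next theorem is a consequence of \cite[Theorem~49]{CE25}. We recall the argument because we need its discrete-time form.

\begin{theorem}[Chen--Eldan]\label{thm:CE}
Suppose that $\op W\le3$, $\beta\le1$, and $\op{\cov(\mu_{t,h})}\le K$ for all $t\in[0,\beta]$ and $h\in\R^n$. Then for every $h$ and every law $\nu$,
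\[
\KL{\nu P_{\beta,h}}{\mu_{\beta,h}}\le\big(1-e^{-6K}/n\big)\KL\nu{\mu_{\beta,h}} .
\]
\end{theorem}

\begin{proof}
Write $\mu=\mu_{\beta,h}$. Observe $Y_s=s(\beta\Gamma)^{1/2}X+B_s$ for $s\in[0,1]$, where $B$ is a Brownian motion independent of $X$. Let $\mu_s,\nu_s$ be the posteriors of $X$ under the priors $\mu,\nu$. Then $\mu_s$ is a Gibbs measure at inverse temperature $(1-s)\beta$. The covariance bound for all its tilts gives $|\mean\nu_s-\mean\mu_s|^2\le2K\,\KL{\nu_s}{\mu_s}$. Put $D(s):=\E\,\KL{\nu_s}{\mu_s}$ with $X\sim\nu$. By the chain rule and Girsanov's theorem,
\[
D'(s)=-\tfrac12\E|(\beta\Gamma)^{1/2}(\mean\nu_s-\mean\mu_s)|^2\ge-6KD(s).
\]
Let $D_i$ be the conditional relative entropy of $x_i$ given the other spins, for the pair $\nu,\mu$. Since $\mu_1$ is a product measure, tensorization and the chain rule give $D(1)\le\sum_iD_i$. Hence $\sum_iD_i\ge e^{-6K}\KL\nu\mu$. Resampling site $i$ lowers the relative entropy by exactly $D_i$, and convexity finishes the proof.
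\end{proof}

\begin{lemma}[{\cite[Lemma~4.4]{Wan26}}]\label{lem:warm}
Run $P_{\beta,h}$ for $N\ge n$ steps from any state, and condition on every site having been updated. The resulting law has density at most $\exp(4\beta\sum_{i\ne j}|W_{ij}|)$ with respect to $\mu_{\beta,h}$.
\end{lemma}

\begin{lemma}[{Bottleneck bound; \cite[Theorem~7.4]{LPW17}}]\label{lem:bottle}
Let $P$ be an ergodic chain reversible for $\mu$. Partition the state space into $A_+,B,A_-$ with no transitions between $A_+$ and $A_-$. Then $\Tmix(1/4;P)\ge\min\{\mu(A_+),\mu(A_-)\}/(4\mu(B))$.
\end{lemma}

\section{Convexity Threshold of the TAP Free Energy}

In this section we prove Theorem~\ref{thm:threshold}. Fix $\beta\in[0,1]$. For $m\in(-1,1)^n$ and $|u|^2=n$, define
\[
Q(m,u):=\frac{u^\top H_\beta(m)u}n=Q_0(m,u)-\frac{\beta u^\top Wu}n,\qquad Q_0(m,u):=\av{u^2/v}+\beta^2\av v-2\beta^2\av{mu}^2 .
\]
Thus $\kappa_n(\beta)=\inf Q$. The infimum of $Q$ over any deterministic set is $1$-Lipschitz in $W$. By Lemma~\ref{lem:conc}, it lies w.o.p.\ within any fixed distance of its mean.

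\subsection{Existence of the Limit}

\begin{proposition}\label{prop:limit}
The limit $\kappa(\beta):=\lim_n\E\kappa_n(\beta)$ exists. For every $\eps>0$ there is $\eta>0$ such that w.o.p.\ $\kappa_n(\beta)\ge\kappa(\beta)-\eps$ and some pair $(m,u)$ satisfies
\[
\|m\|_\infty\le1-\eta,\qquad|u|^2=n,\qquad\|u\|_\infty\le1/\eta,\qquad Q(m,u)\le\kappa(\beta)+\eps .
\]
\end{proposition}

\begin{proof}
For $r\in[-1,1]$, obtain $Q^r$ from $Q$ by replacing $-2\av{mu}^2$ with $2r^2-4r\av{mu}$. Since $|\av{mu}|\le1$, we have $Q=\min_rQ^r$. The deterministic part of $nQ^r$ is a sum over sites. Let $\kappa_n^r:=\inf Q^r$ and $\kappa^r:=\inf_n\E\kappa_n^r$. Both are finite and $8$-Lipschitz in $r$.

Split the sites into blocks of sizes $n_j$, and consider only those $u$ whose blocks satisfy $|u^j|^2=n_j$. Compare $X_u:=u^\top Wu$ with $X'_u:=\sum_j(u^j)^\top W^ju^j$, where the $W^j\sim\mathrm{GOE}(n_j)$ are independent. By Cauchy--Schwarz,
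\[
\E(X_u-X_w)^2=4n-\frac{4(u^\top w)^2}n\ge4n-4\sum_j\frac{((u^j)^\top w^j)^2}{n_j}=\E(X'_u-X'_w)^2 .
\]
By Lemma~\ref{lem:SF}, the expected infimum of $nQ^r$ over a product set is therefore at most the sum of the corresponding expected infima for the blocks.

Choose $n_0$ with $\E\kappa_{n_0}^r<\kappa^r+\eps/2$. By monotone convergence, this remains true if we require $\|m\|_\infty\le1-\eta$ with $\eta\le n_0^{-1/2}$ small enough. Use blocks of size $n_0$, and set $m_i=0$, $u_i=1$ on the fewer than $n_0$ leftover sites. We obtain
\[
\limsup_n\E\inf\{Q^r(m,u):\|m\|_\infty\le1-\eta,\ \|u\|_\infty\le1/\eta\}\le\kappa^r+\eps/2 .
\]
In particular $\E\kappa_n^r\to\kappa^r$. Concentration on a finite net of values of $r$ now gives $\E\kappa_n(\beta)\to\min_r\kappa^r$. The last display at a minimizing $r$, together with concentration and $Q\le Q^r$, gives the required pair.
\end{proof}

\subsection{Location of the Threshold}

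For $0\le t<\beta\le1$, formula \eqref{eq:hess} gives
\begin{equation}\label{eq:mono}
H_t-\frac t\beta H_\beta=\Big(1-\frac t\beta\Big)\Big[\diag(1/v)-t\beta\Big(\av vI-\frac2nmm^\top\Big)\Big]\succeq\Big(1-\frac t\beta\Big)(1-t\beta)I .
\end{equation}
Next let $g$ be a standard Gaussian vector. For $|u|^2=|w|^2=n$ and $\rho=\av{uw}$, the squared increments of $u^\top Wu$ and $2g^\top u$ are $4n(1-\rho^2)$ and $8n(1-\rho)$, and the first is the smaller. So Lemma~\ref{lem:SF} gives, for any deterministic set $\mathcal A$ of pairs,
\begin{equation}\label{eq:SF}
\E\inf_{\mathcal A}Q\ge\E\inf_{\mathcal A}\big[Q_0-2\beta\av{gu}\big].
\end{equation}
Put $b:=\beta^2\av v$ and $U:=\av{u^2/v}\ge1$. Cauchy--Schwarz gives $\av{mu}^2\le\av{m^2u^2/v}\av v=(U-1)\av v$, whence
\begin{equation}\label{eq:Q0}
Q_0\ge1+b+(1-2b)(U-1).
\end{equation}
Finally, let $p_\tau:=\PP[|g_1|>\tau]$ and $q_\tau:=\E[g_1^2\mathbf 1_{|g_1|>\tau}]=p_\tau+\tau\sqrt{2/\pi}\,e^{-\tau^2/2}$. We need the values
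\[
p_{0.74}\approx0.45930,\qquad q_{0.74}\approx0.90832,\qquad p_{0.6}\approx0.54851,\qquad q_{0.6}\approx0.94838 .
\]

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Convergence follows from Proposition~\ref{prop:limit}. The function $\kappa_n$ is $(\op W+4)$-Lipschitz in $\beta$, so $\kappa$ is continuous. By \eqref{eq:mono}, $\kappa(\beta)\ge0$ implies $\kappa(t)>0$ for all $t<\beta$. It remains to show that $\kappa(0.61)>0>\kappa(0.65)$.

Let $\beta=0.61$, so that $2b<1$, and let $\alpha:=0.74^2=0.5476$. If $b\ge(1-\alpha)/2=0.2262$, then \eqref{eq:Q0} gives
\[
Q_0-2\beta\av{gu}\ge1.2262-1.22\av{g^2}^{1/2}.
\]
Otherwise $Q_0\ge1-\alpha+b+\alpha U$. Since $2\beta\av{gu}\le\alpha U+\beta^2\av{g^2v}/\alpha$, we then have
\[
Q_0-2\beta\av{gu}\ge1-\alpha-\beta^2\av{(g^2/\alpha-1)_+}.
\]
The two lower bounds do not depend on $(m,u)$. They converge in $L^1$ to $0.0062$ and to
\[
1-\alpha-\beta^2(q_{0.74}/\alpha-p_{0.74})>0.4524-0.3721\cdot1.2>0.005 .
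\]
So \eqref{eq:SF} gives $\kappa(0.61)>0$.

Now let $\beta=0.65$ and $\tau=0.6$. Let $y$ be a top eigenvector of $W$ with $|y|^2=n$ and a random sign. It is uniform on the sphere and independent of the eigenvalues. Put $S:=\{i:|y_i|>\tau\}$, $w:=y\mathbf 1_S$ and $\hat q:=\av{w^2}\ge1-\tau^2$. Take $u=w/\sqrt{\hat q}$, set $m_i=0$ on $S$, and let $m_i\to1$ off $S$. This gives
\[
\kappa_n(\beta)\le1+\beta^2|S|/n-\beta w^\top Ww/(n\hat q).
\]
Write $w=\hat qy+w_\perp$ with $w_\perp\perp y$, so that $w^\top Ww=n\hat q^2\lambda_{\max}(W)+w_\perp^\top Ww_\perp$. By orthogonal invariance, the last term has conditional mean $|w_\perp|^2(\tr W-\lambda_{\max}(W))/(n-1)$ given $y$ and the eigenvalues. Since $|S|/n\to p_\tau$ and $\hat q\to q_\tau$, taking expectations gives
\[
\kappa(0.65)\le1+\beta^2p_\tau-2\beta q_\tau<1+0.4225\cdot0.5486-1.3\cdot0.9483<0.\qedhere
\]
\end{proof}

\section{Optimal Mixing below the Threshold}

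We prove the covariance criterion in Section~\ref{sec:criterion}, verify its hypotheses in Section~\ref{sec:resolvent}, and deduce Theorem~\ref{thm:main}(a) in Section~\ref{sec:mixing}.

\subsection{The Covariance Criterion}\label{sec:criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Note that $0\preceq\Gamma\preceq6I$. Define
\[
\Phi_t(h):=\log\sum_x\exp\Big(\frac t2x^\top Wx+h^\top x\Big),\qquad\Psi_t(h):=\max_{m\in[-1,1]^n}\big[h^\top m-F_t(m)\big].
\]
The gradient and Hessian of $\Phi_t$ are the mean and covariance of $\mu_{t,h}$. The function $F_t$ is strongly convex and its gradient blows up at the boundary of the cube. Hence the maximizer is $\hat m=\hat m_t(h)$, it is smooth in $(t,h)$, and
\[
\nabla\Psi_t=\hat m,\qquad\nabla^2\Psi_t=H_t(\hat m)^{-1}\preceq c^{-1}I,\qquad\partial_t\Psi_t=\tfrac12\hat m^\top W\hat m+\tfrac12tn\av{1-\hat m^2}^2 .
\]
Using $x^\top Wx=x^\top\Gamma x-3n$ for $\Phi_t$, and the definition of $\cR_t$ for $\Psi_t$, we get
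\begin{align*}
2\partial_t\Phi_t&=\tr(\Gamma\nabla^2\Phi_t)+\nabla\Phi_t^\top\Gamma\nabla\Phi_t-3n,\\
2\partial_t\Psi_t&=\tr(\Gamma\nabla^2\Psi_t)+\nabla\Psi_t^\top\Gamma\nabla\Psi_t-3n-\cR_t(\hat m).
\end{align*}
Let $e_t:=\nabla\Phi_t-\nabla\Psi_t$. Then $|e_t|\le2\sqrt n$, and $e_0=0$ because $\Phi_0=\Psi_0$. Differentiate both equations in $h$ and subtract. The identity
\[
\nabla^2\Phi_t\,\Gamma\nabla\Phi_t-\nabla^2\Psi_t\,\Gamma\nabla\Psi_t=(\nabla e_t)\Gamma\nabla\Phi_t+\nabla^2\Psi_t\,\Gamma e_t
\]
yields
\begin{equation}\label{eq:linear}
\partial_te_t=\mathcal L_te_t+\omega_t,\qquad\omega_t:=\nabla^2\Psi_t\big(\Gamma e_t+\tfrac12(\nabla\cR_t)(\hat m)\big).
\end{equation}
Here $\mathcal L_tf:=\frac12\tr(\Gamma\nabla^2f)+(\Gamma\nabla\Phi_t)^\top\nabla f$ acts on each coordinate.

Fix $T\le\beta$, and solve $dY_s=\Gamma\nabla\Phi_{T-s}(Y_s)\,ds+\Gamma^{1/2}dB_s$ with $Y_0=h$. The drift is bounded and Lipschitz. Apply It\^o's formula to $e_{T-s}(Y_s)$. The stochastic integral is a martingale because $\op{\nabla e_t}\le n+c^{-1}$. So \eqref{eq:linear} gives
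\[
e_T(h)=\E\int_0^T\omega_{T-s}(Y_s)\,ds .
\]
The bounded function $M(t):=\sup_h|e_t(h)|$ therefore satisfies $M(T)\le c^{-1}\int_0^T(6M(t)+L/2)\,dt$. By Gr\"onwall's inequality, $M(t)\le M_0:=Le^{6/c}$ on $[0,\beta]$. This is the first claim.

Since $\nabla\Psi_t$ is $c^{-1}$-Lipschitz, we obtain $|\nabla\Phi_t(h+y)-\nabla\Phi_t(h)|\le c^{-1}+2M_0$ whenever $|y|\le1$. Let $y$ be a unit vector and $Z:=y^\top(x-\nabla\Phi_t(h))$ with $x\sim\mu_{t,h}$. Then
\[
\log\E e^{\pm Z}=\Phi_t(h\pm y)-\Phi_t(h)\mp y^\top\nabla\Phi_t(h)\le c^{-1}+2M_0 .
\]
As $Z^2\le e^Z+e^{-Z}$, the variance of $Z$ is at most $2\exp(c^{-1}+2M_0)$.
\end{proof}

\subsection{The Resolvent Estimate}\label{sec:resolvent}

\begin{proposition}\label{prop:resolvent}
For every $\beta<\beta_*$ there are $c,L>0$ such that the hypotheses of Theorem~\ref{thm:criterion} hold w.o.p.
\end{proposition}

\begin{proof}
Let $c:=\frac12\min\{\kappa(\beta)/2,\,1-\beta^2\}$ and
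\[
\cK:=\{W:\op W\le3,\ H_t(m)\succeq cI\text{ for all }t\in[0,\beta],\ m\in(-1,1)^n\}.
\]
This set is closed and convex, since $H_t(m)$ is affine in $W$. Define $\cK_0$ in the same way, with $5/2$ and $2c$ in place of $3$ and $c$. By Proposition~\ref{prop:limit} and \eqref{eq:mono}, $W\in\cK_0$ w.o.p. Every matrix within Frobenius distance $c$ of $\cK_0$ lies in $\cK$.

We first drop the rank-one term of the Hessian. For $t\in[0,\beta]$ and $v\in(0,1]^n$, set
\[
V:=\diag v,\qquad A:=tW-t^2\av vI,\qquad R:=(I-VA)^{-1},\qquad G:=RV=(V^{-1}-A)^{-1}.
\]
On $\cK$ we have $G^{-1}\succeq H_t(m)\succeq cI$ and $R=I+GA$. So $\op G$ and $\op R$ are bounded, however small the entries of $v$ are. Their differentials are
\begin{equation}\label{eq:diff}
dG=R\,(dV)\,R^\top+G\,(dA)\,G,\qquad dR=R\,(dV)AR+G\,(dA)\,R .
\end{equation}
Hence $G$ and $R$ are Lipschitz in operator norm with respect to $|t-t'|+\|v-v'\|_\infty$. Define
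\[
\cD_t(v):=\tr(\Gamma G)-3n\av v-tn\av v^2 .
\]
We show that w.o.p.\ $|\nabla\cD_t(v)|\le C$ for all $t$ and $v$.

\medskip\noindent\emph{Step 1: the mean.} Allow $v$ to be any complex vector within $\ell^\infty$-distance $r_0$ of $(0,1]^n$. For a small constant $r_0$ with $\beta(1+r_0)<1$, the matrices $R$ and $G=RV$ remain bounded on $\cK$ and are holomorphic in $v$.

Gaussian integration by parts holds under $\E_\cK$ up to exponentially small errors. To see this, insert the Lipschitz cutoff $(1-\operatorname{dist}(W,\cK_0)/c)_+$, which equals $1$ on $\cK_0$ and vanishes off $\cK$. The derivative of $G$ in $W$ is $tG(dW)G$. So for every deterministic $B$ of bounded operator norm,
\begin{align}
\E_\cK\av{BWG}&=t\,\E_\cK\big[\av G\av{BG}+n^{-1}\av{BG^2}\big]+O(n^{-1})\notag\\
&=t\,\E_\cK\av G\,\E_\cK\av{BG}+O(n^{-1}).\label{eq:ibp}
\end{align}
The second equality uses Lemma~\ref{lem:conc}: the function $\av{BG}$ is $O(n^{-1/2})$-Lipschitz, so its variance is $O(n^{-2})$.

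Put $\delta(t):=\E_\cK\av G-\av v$. The identity $G=V+VAG$ and \eqref{eq:ibp} give
\[
\E_\cK\av{BG}=\av{BV}+t^2\delta(t)\,\E_\cK\av{BVG}+O(n^{-1}).
\]
Taking $B=I$ and then $B=V$, we find
\[
\delta(t)\big(1-t^2\av{v^2}\big)=O\big(|\delta(t)|^2+n^{-1}\big).
\]
The factor $1-t^2\av{v^2}$ is bounded away from zero. Moreover $\delta$ is continuous and $\delta(0)=0$. Hence $\delta(t)=O(n^{-1})$ on $[0,\beta]$. Now \eqref{eq:ibp} with $B=I$ gives $\E_\cK\av{WG}=t\av v^2+O(n^{-1})$. Therefore $\E_\cK\cD_t(v)=O(1)$, uniformly in $t$ and in the complex vector $v$.

For real $v$ and $w\in\{\pm1\}^n$, apply Cauchy's estimate to $z\mapsto\E_\cK\cD_t(v+zw)$ on $|z|<r_0$. It gives $|w^\top\E_\cK\nabla\cD_t(v)|\le C$ for every such $w$. Thus
\begin{equation}\label{eq:meangrad}
|\E_\cK\nabla\cD_t(v)|\le\|\E_\cK\nabla\cD_t(v)\|_1\le C .
\end{equation}

\noindent\emph{Step 2: uniformity.} Consider $\theta=(t,v,w)\in[0,\beta]\times(0,1]^n\times\{w:|w|\le1\}$, with the metric $d(\theta,\theta'):=|t-t'|+\|v-v'\|_\infty+|w-w'|$. By \eqref{eq:diff},
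\[
X_\theta:=w^\top\nabla\cD_t(v)=\tr\big(\diag(w)R^\top\Gamma R\big)-t^2\av w\tr(G\Gamma G)-n\av w(3+2t\av v).
\]
The last term is deterministic. The differential of $X_\theta$ in $W$ is a sum of a bounded number of terms $\tr(DM_1(dW)M_2)$. Here $D$ is $\diag(w)$ or $\av wI$, so it is linear in $w$ with $\fr D\le|w|$. The matrices $M_1,M_2$ are products of $t,R,R^\top,G,\Gamma$, so in operator norm they are bounded and Lipschitz in $(t,v)$. It follows that $X_\theta-X_{\theta'}$ is $Cd(\theta,\theta')$-Lipschitz on the convex set $\cK$.

By Lemma~\ref{lem:conc}, the process $X_\theta-\E_\cK X_\theta$ satisfies the hypothesis of Lemma~\ref{lem:dudley} with $\sigma=C/\sqrt n$. The parameter set has bounded diameter and covering numbers at most $(C/\eps)^{2n+1}$, and $X_\theta=0$ when $w=0$. Hence
\[
\E_\cK\sup_\theta|X_\theta-\E_\cK X_\theta|\le C .
\]
This supremum is itself $C$-Lipschitz on $\cK$, so it is bounded by a constant w.o.p. With \eqref{eq:meangrad}, this bounds $|\nabla\cD_t(v)|$ for all $t$ and $v$.

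\medskip\noindent\emph{Step 3: the rank-one term.} Let $v=1-m^2$, $N_0:=m^\top Gm/n$ and $N_1:=m^\top G\Gamma Gm/n$. The Sherman--Morrison formula gives
\[
\cR_t(m)=\cD_t(v)+\frac{2t^2N_1}{1-2t^2N_0},\qquad\frac1{1-2t^2N_0}=1+\frac{2t^2}nm^\top H_t(m)^{-1}m\in[1,1+2/c].
\]
Since $|m|^2\le n$ and $\|v-v'\|_\infty\le2|m-m'|$, both $N_0$ and $N_1$ are bounded and $C$-Lipschitz in $m$. The gradient of $\cD_t(1-m^2)$ in $m$ has norm at most $2|\nabla\cD_t(v)|$. Thus $|\nabla\cR_t(m)|\le L$ for a constant $L$.
\end{proof}

\subsection{Optimal Mixing of Glauber Dynamics}\label{sec:mixing}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By Proposition~\ref{prop:resolvent} and Theorem~\ref{thm:criterion}, the hypotheses of Theorem~\ref{thm:CE} hold w.o.p.\ with $K=K(\beta)$. We finish as in \cite{Wan26}. After $\lceil n\log(2n/\eps)\rceil$ steps, every site has been updated except with probability $\eps/2$. On that event, Lemma~\ref{lem:warm} bounds the relative entropy of the conditional law by $12n^2$, for every $h$. A further $\lceil e^{6K}n\log(24n^2/\eps^2)\rceil$ steps reduce it to $\eps^2/2$. By Pinsker's inequality, the conditional law is then within $\eps/2$ of equilibrium in total variation.
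\end{proof}

\section{Exponentially Slow Mixing above the Threshold}

In this section we prove Theorem~\ref{thm:main}(b). We write $H=H_\beta$ and $F^h(m):=F_\beta(m)-h^\top m$.

\subsection{A Separating Saddle}

Suppose that two directions are soft at the same $m$. Some combination of them is small on a positive fraction of the sites, and lowering $v$ on those sites makes it much softer. Near $\beta_*$ this is impossible, as the next lemma shows.

\begin{lemma}\label{lem:second}
Let $\beta\in[1/2,1]$ and $c_0:=10^{-9}$. W.o.p., if $\kappa_n(\beta)\ge-c_0$, then $\lambda_2(H(m))\ge c_0$ for every $m\in(-1,1)^n$.
\end{lemma}

\begin{proof}
First suppose that $\av v\le10^{-3}$. By \eqref{eq:Q0} and the bound $2\beta\av{gu}\le U/2+2\av{g^2v}$,
\[
Q_0-2\beta\av{gu}\ge0.498-2\big(10^{-3}\av{g^4}\big)^{1/2}.
\]
The right side has mean greater than $1/3$. By \eqref{eq:SF} and concentration, w.o.p.\ $H(m)\succeq I/4$ for all such $m$.

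Now suppose that $\av v>10^{-3}$. Let $u^1,u^2$ be orthogonal eigenvectors of norm $\sqrt n$ for the two smallest eigenvalues of $H(m)$. Put $u:=u^1\cos\theta+u^2\sin\theta$ with $\theta$ uniform, so that $Q(m,u)\le\lambda_2(H(m))$. Let $S:=\{i:|u_i|\le\beta v_i/2\}$. Define $m'$ by setting $v_i'=v_i/2$ on $S$ and $v'_i=v_i$ off $S$, and giving $m_i'$ the sign of $u_i$.

Then $\av{m'u}\ge|\av{mu}|$. On $S$, the quantity $u_i^2/v_i+\beta^2v_i$ changes by $u_i^2/v_i-\beta^2v_i/2\le-\beta^2v_i/4$. Hence
\[
\kappa_n(\beta)\le Q(m',u)\le\lambda_2(H(m))-\frac{\beta^2}4\av{v\mathbf 1_S}.
\]
Let $\rho_i:=((u_i^1)^2+(u_i^2)^2)^{1/2}$, so that $\av\rho\le\sqrt2$. Since $\PP[|\cos\theta|\le y]\ge2y/\pi$ for $y\in[0,1]$, we have $\PP_\theta[i\in S]\ge\beta v_i/(\pi(1+\rho_i))$. Averaging over $\theta$ and using Cauchy--Schwarz gives
\[
\lambda_2(H(m))-\kappa_n(\beta)\ge\frac{\beta^3}{4\pi}\Big\langle\frac{v^2}{1+\rho}\Big\rangle\ge\frac{\beta^3\av v^2}{4\pi(1+\sqrt2)}\ge2c_0.\qedhere
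\]
\end{proof}

\begin{proposition}\label{prop:saddle}
There is $\beta_1\in(\beta_*,1)$ such that, for each $\beta\in(\beta_*,\beta_1)$, there are $\eta,a>0$ and $t_0\in(0,\eta^2/2]$ with the following property. W.o.p.\ there exist $m^0,u$ with $\|m^0\|_\infty\le1-\eta$, $|u|^2=n$ and $\|u\|_\infty\le1/\eta$ such that, for $h:=\nabla F_\beta(m^0)$:
\begin{enumerate}
\item[(i)] $F^h(m)\ge F^h(m^0)$ for all $m\in[-1,1]^n$ with $u^\top(m-m^0)=0$;
\item[(ii)] $F^h(m^0\pm t_0u)\le F^h(m^0)-an$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r:=c_0/48$. By Theorem~\ref{thm:threshold}, we can choose $\beta_1$ so that $\eps:=-\kappa(\beta)\in(0,c_0r/8]$ for $\beta\in(\beta_*,\beta_1)$. By Proposition~\ref{prop:limit} and Lemma~\ref{lem:second}, w.o.p.
\[
H(m)\succeq-2\eps I\quad\text{and}\quad\lambda_2(H(m))\ge c_0\qquad\text{for all }m,
\]
and there is a pair $(m^0,u)$ with the stated bounds and $Q(m^0,u)\le-\eps/2$.

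For $|t|\le\eta^2/2$ we have $\|m^0+tu\|_\infty\le1-\eta/2$. On this interval $t\mapsto Q(m^0+tu,u)$ is Lipschitz with a constant depending only on $\eta$. So it is at most $-\eps/4$ for $|t|\le t_0$, where $t_0$ is a small constant. Since $\nabla F^h(m^0)=0$, part (ii) holds with $a=\eps t_0^2/8$.

For (i), let $z\perp u$ be a unit vector, and let $m\in(-1,1)^n$ satisfy $|m-m^0|\le r\sqrt n$. Let $m_i'$ be whichever of $m_i,m_i^0$ has smaller absolute value. The term $\diag(1/v)$ in \eqref{eq:hess} is no larger at $m'$ than at $m$ or $m^0$. The last term of \eqref{eq:hess} is $(6/\sqrt n)$-Lipschitz in operator norm. Hence
\[
H(m')\preceq H(m)+6rI,\qquad H(m')\preceq H(m^0)+6rI .
\]
The trace of $H(m')$ on the plane spanned by $z$ and $u$ is at least the sum of its two smallest eigenvalues. Therefore
\[
c_0-2\eps\le z^\top H(m')z+Q(m',u)\le z^\top H(m)z+12r ,
\]
and so $z^\top H(m)z\ge c_0/2$.

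Consider $s\mapsto F^h(m^0+sz)$ inside the open cube, where $0\le s\le2\sqrt n$. Its derivative vanishes at $0$. Its second derivative is at least $c_0/2$ for $s\le r\sqrt n$ and at least $-2\eps$ afterwards. Since $c_0r/2\ge4\eps$, the function is nondecreasing. This proves (i) on the open cube, and continuity extends it to the closed cube.
\end{proof}

\subsection{TAP Estimates for Restricted Partition Functions}\label{sec:tapbounds}

For a set $A\subseteq\{\pm1\}^n$ and a law $\nu$, define
\[
Z_h(A):=\sum_{x\in A}e^{\beta x^\top Wx/2+h^\top x},\qquad\cG_h(\nu):=\E_\nu\Big[\frac\beta2x^\top Wx+h^\top x\Big]+\mathsf S(\nu).
\]
The Gibbs variational principle says that $\log Z_h(A)$ is the maximum of $\cG_h(\nu)$ over laws on $A$. The objects in Proposition~\ref{prop:saddle} depend on $W$, so both of the following estimates have to be uniform.

\begin{lemma}\label{lem:upper}
Let $\beta\le1$ and $\delta>0$. W.o.p., for all $h$ and all nonempty $A$,
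\[
\log Z_h(A)\le-\min_{m\in\conv A}F^h(m)+\delta n .
\]
\end{lemma}

\begin{proof}
Fix an integer $k$. For a tuple $X=(x^1,\dots,x^k)$ of configurations, let $\bar m$ be its empirical mean and $\bar\Sigma:=k^{-1}\sum_j(x^j-\bar m)(x^j-\bar m)^\top$. Put
\[
\Lambda(X):=\frac{k\beta}2\tr(W\bar\Sigma)-\frac{k^2\beta^2}{4n}\fr{\bar\Sigma}^2-k\sum_i\mathsf s(\bar m_i).
\]
The exponential of the first two terms has mean one over $W$. Also $\binom kj\le e^{k\mathsf s(2j/k-1)}$. Hence $\E\sum_Xe^{\Lambda(X)}\le(k+1)^n$. By Markov's inequality, w.o.p.\ $\sum_Xe^{\Lambda(X)}\le(2k+2)^n$ and $\op W\le3$. We work on this event.

Let $\nu$ be any law, with mean $m$ and covariance $\Sigma$. The variational principle applied to $\nu^{\otimes k}$ gives
\[
k\mathsf S(\nu)+\E_{\nu^{\otimes k}}\Lambda\le n\log(2k+2).
\]
We have $\E\bar\Sigma=(1-1/k)\Sigma$, and $\E\,\mathsf s(\bar m_i)\le\mathsf s(m_i)$ by concavity. Moreover $0\preceq\bar\Sigma\preceq k^{-1}\sum_j(x^j-m)(x^j-m)^\top$, and
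\begin{equation}\label{eq:norm}
|x-m|^2=n\av v-2m^\top(x-m).
\end{equation}
Consequently
\[
\E\fr{\bar\Sigma}^2\le\fr\Sigma^2+k^{-1}\E_\nu|x-m|^4\le\fr\Sigma^2+k^{-1}\big(n^2\av v^2+4n\fr\Sigma\big).
\]
Substituting these bounds and using $|\tr(W\Sigma)|\le3n$, we obtain
\begin{equation}\label{eq:onestate}
\cG_h(\nu)\le-F^h(m)+\fr\Sigma+\frac{k\fr\Sigma^2}{4n}+\frac{n(\log(2k+2)+2)}k .
\end{equation}

Now let $\nu$ attain $\log Z_h(A)$. Revealing the spin at a uniformly random site lowers the expected trace of the covariance by at least $\fr\Sigma^2/n$. The trace starts at most $n$. Iterating, we find a set of at most $\sqrt n$ sites such that, given their spins, $\E\fr\Sigma^2\le n^{3/2}$. This conditioning lowers the average of $\cG_h$ by at most $\sqrt n\log2$. Every conditional law has its mean in $\conv A$. Apply \eqref{eq:onestate} to these laws, average, and take $k$ large in terms of $\delta$.
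\end{proof}

\begin{lemma}\label{lem:lower}
Let $0<\beta<1$ and $\eta,\delta>0$. W.o.p., for every $m$ with $\|m\|_\infty\le1-\eta$ there is a law $\nu$ with
\[
\op{\E_\nu(x-m)(x-m)^\top}\le\delta n,\qquad\cG_0(\nu)\ge-F_\beta(m)-\delta n .
\]
\end{lemma}

\begin{proof}
First fix a deterministic $m$ and a small $\gamma>0$. Let $\pi$ be the product law with mean $m$. Write $\xi:=x-m$ and $M_\nu:=\E_\nu\xi\xi^\top$, and set
\[
f_m(W):=\max\Big\{\frac\beta2\tr(WM_\nu)-\KL\nu\pi:\ \fr{M_\nu}\le\gamma n\Big\}-\frac{\beta^2n}4\av v^2 .
\]
The law $\pi$ is feasible for large $n$, and $f_m$ is $(\gamma n/2)$-Lipschitz. Every feasible law has $|\E_\nu\xi|\le\sqrt{\gamma n}$.

We bound $f_m$ from below by planting. Draw $x\sim\pi$ independently of $W$, and put $\widetilde W:=W+\beta\xi\xi^\top/n$. Given $x$, the density of $\widetilde W$ relative to the GOE law is
\[
L_x=\exp\Big(\frac\beta2\xi^\top\widetilde W\xi-\frac{\beta^2|\xi|^4}{4n}\Big).
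\]
Let $L:=\E_\pi L_x$, let $\nu:=\pi L_x/L$ be the posterior, and let $x'$ be a fresh sample from $\nu$, with $\xi':=x'-m$. In this planted experiment $\PP[L<e^{-\sqrt n}]\le e^{-\sqrt n}$. Also $\PP[|\xi|^2>n/\beta]=O(1/n)$ by \eqref{eq:norm} and Chebyshev's inequality.

The triple $(x,x',\widetilde W)$ has density $L_xL_{x'}/L$ relative to $\pi\otimes\pi\otimes\mathrm{GOE}$. For fixed $s>0$, let $\mathcal B$ be the event that $|\xi|^2\le n/\beta$ and $|\xi^\top\xi'|>sn$. Integrating out the matrix gives
\[
\PP\big[\mathcal B,\ L\ge e^{-\sqrt n}\big]\le e^{\sqrt n}\,\E_{\pi\otimes\pi}\Big[\mathbf 1_{\mathcal B}\exp\Big(\frac{\beta^2(\xi^\top\xi')^2}{2n}\Big)\Big].
\]
Under $\pi\otimes\pi$ and given $\xi$, the variable $\xi^\top\xi'$ is sub-Gaussian with variance proxy $|\xi|^2$, by Hoeffding's lemma. For $|\xi|^2\le n/\beta$ and $\lambda\in(\beta^2,\beta)$, the conditional mean of $\exp(\lambda(\xi^\top\xi')^2/(2n))$ is thus at most $(1-\lambda/\beta)^{-1/2}$. So the right side above is at most $C\exp(\sqrt n-(\lambda-\beta^2)s^2n/2)$. Since $|\xi^\top\xi'|\le4n$, we conclude that
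\[
\E\fr{M_\nu}^2=\E(\xi^\top\xi')^2=o(n^2),
\]
uniformly in $m$.

With probability $1-o(1)$, then, the posterior is feasible and $L\ge e^{-\sqrt n}$. On that event, Jensen's inequality and \eqref{eq:norm} give
\[
\frac\beta2\tr(\widetilde WM_\nu)-\KL\nu\pi=\log L+\frac{\beta^2}{4n}\E_\nu|\xi|^4\ge\frac{\beta^2n}4\av v^2-\sqrt\gamma\,n-\sqrt n .
\]
As $\fr{\widetilde W-W}\le4$, it follows that $f_m(W)\ge-4\sqrt\gamma\,n$ with probability $1-o(1)$. Lemma~\ref{lem:conc} now yields $\E f_m\ge-5\sqrt\gamma\,n$ for large $n$, and then
\[
\PP\big[f_m(W)<-6\sqrt\gamma\,n\big]\le2e^{-n/\gamma}.
\]
The grid $(\sqrt\gamma\,\mathbb Z)^n\cap[-1+\eta,1-\eta]^n$ has at most $(3/\sqrt\gamma)^n$ points. For small $\gamma$, therefore, w.o.p.\ $f_m(W)\ge-6\sqrt\gamma\,n$ at every grid point.

Let $\nu$ attain $f_m(W)$ at a grid point $m$. Expanding the Hamiltonian and the entropy around $m$ gives
\[
\cG_0(\nu)=-F_\beta(m)+f_m(W)+(\beta Wm-\artanh m)^\top\E_\nu\xi\ge-F_\beta(m)-C_\eta\sqrt\gamma\,n .
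\]
For a general $m$, round each coordinate toward zero and use the law attached to that grid point. This changes $F_\beta$ by at most $C_\eta\sqrt\gamma\,n$, and the second-moment matrix around $m$ has norm at most $4\gamma n$. Take $\gamma$ small in terms of $\eta$ and $\delta$.
\end{proof}

\subsection{The Bottleneck}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
First let $\beta\in(\beta_*,\beta_1)$, and take $m^0,u,h$ from Proposition~\ref{prop:saddle}. Then $|h|\le C\sqrt n$, so $|\log Z_h(A)|\le Cn$ for every nonempty $A$. Define
\[
A_\pm:=\{x:\pm u^\top(x-m^0)>2/\eta\},\qquad B:=\{x:|u^\top(x-m^0)|\le2/\eta\}.
\]
Flipping one spin changes $u^\top x$ by at most $2/\eta$, so there are no transitions between $A_+$ and $A_-$. Fix a small $\delta>0$, and work on the events of Lemmas~\ref{lem:upper} and~\ref{lem:lower}, the latter with $\eta/2$ in place of $\eta$.

Let $m\in\conv B$. The points $m^0\pm\eta^2u$ lie in the cube. A convex combination of $m$ with one of them, giving it weight $O(1/n)$, lies on the hyperplane $u^\top(\cdot-m^0)=0$. This moves each coordinate of $m$ by $O(1/n)$ and so changes $F^h$ by $O(\log n)$. By Proposition~\ref{prop:saddle}(i) and Lemma~\ref{lem:upper},
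\begin{equation}\label{eq:slab}
\log Z_h(B)\le-F^h(m^0)+2\delta n .
\end{equation}

Let $\nu_\pm$ be the laws given by Lemma~\ref{lem:lower} at $m^\pm:=m^0\pm t_0u$. Their means lie within $\sqrt{\delta n}$ of $m^\pm$, so $\cG_h(\nu_\pm)\ge-F^h(m^\pm)-C\sqrt\delta\,n$. Since $u^\top(m^\pm-m^0)=\pm t_0n$, Chebyshev's inequality gives $\nu_\pm(A_\pm^c)\le4\delta/t_0^2$. Splitting $\nu_\pm$ over $A_\pm$ and its complement, we get
\[
\cG_h(\nu_\pm)\le\log2+\log Z_h(A_\pm)+2Cn\,\nu_\pm(A_\pm^c).
\]
Together with Proposition~\ref{prop:saddle}(ii), this yields
\begin{equation}\label{eq:wells}
\log Z_h(A_\pm)\ge-F^h(m^0)+an-C\sqrt\delta\,n ,
\end{equation}
where $C$ does not depend on $\delta$. For small $\delta$, \eqref{eq:slab} and \eqref{eq:wells} give
\begin{equation}\label{eq:ratio}
\mu_{\beta,h}(B)\le e^{-an/2}\min\{\mu_{\beta,h}(A_+),\mu_{\beta,h}(A_-)\},
\end{equation}
and Lemma~\ref{lem:bottle} proves the claim.

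Now let $\beta\ge\beta_1$. Fix $\beta'\in(\beta_*,\beta_1)$ and put $n':=\lfloor(\beta'/\beta)^2n\rfloor$. The restriction of $\beta W$ to the first $n'$ sites equals $(\beta'+O(1/n))W'$, where $W'\sim\mathrm{GOE}(n')$. Apply the first case to $\beta'W'$ to obtain a field $h'$ and sets $A_\pm,B$. The $O(1/n)$ discrepancy changes the Hamiltonian by $O(1)$, so it changes \eqref{eq:ratio} only by a constant factor.

Set $h_i:=h_i'-\beta\sum_{j>n'}W_{ij}$ for $i\le n'$, and $h_i:=M$ for $i>n'$. As $M\to\infty$, the last $n-n'$ spins freeze at $+1$, and the first $n'$ spins converge in law to the subsystem with field $h'$. Regard $A_\pm,B$ as conditions on the first $n'$ spins. For a sufficiently large finite $M$, inequality \eqref{eq:ratio} holds with $e^{-an'/4}$ in place of $e^{-an/2}$. Lemma~\ref{lem:bottle} completes the proof.
\end{proof}

\end{document}
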